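\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\e}{\varepsilon}
\newcommand{\HH}{\mathcal H^1}
\newcommand{\BB}{\mathcal B}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\wsto}{\stackrel{*}{\rightharpoonup}}
\newcommand{\res}{\llcorner}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Local symmetry in phase-field fracture]{On the principle of local symmetry for limits of phase-field fracture equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

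\begin{document}

\begin{abstract}
We study bounded-energy equilibria of the phase-field fracture functional in plane isotropic elasticity as the internal length tends to zero. Suppose that the displacements converge in $L^2$ and that the damaged zones shrink to an arc of class $C^{1,\alpha}$. We prove that the limit displacement has stress intensity factors at the tip of the arc and that $K_IK_{II}=0$. No minimality, no convergence of the energies and no boundary condition on the crack faces is assumed. If the limit crack has multiplicity one at the tip, we obtain Griffith's criterion and, for anisotropic toughness, the torque balance derived formally by Hakim and Karma. For stable equilibria and isotropic toughness we then obtain $K_{II}=0$, which is the principle of local symmetry. The proofs combine covariant inner variations, a monotonicity formula for the crack opening and holomorphic test fields.
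\end{abstract}

\maketitle

\section{Introduction}

Let $B\subset\R^2$ be the unit disc, seen as part of an elastic body with Lam\'e coefficients $\mu>0$ and $\lambda>-\mu$. For a displacement $u$ we write
$$e(u)=\tfrac12(Du+Du^T),\qquad \sigma(u)=\mathbb Ae(u)=\lambda\tr e(u)\,\Id+2\mu e(u),\qquad W(e)=\tfrac12\mathbb Ae:e .$$
Let $\gamma$ be a norm on $\R^2$ such that $\gamma^2$ is $C^2$ with positive definite Hessian away from the origin. Given parameters $\e\to0$ and $0<\eta_\e\to0$, the \emph{phase-field fracture energy} is
\begin{equation}\label{energy}
\mathcal F_\e(u,v):=\int_B(\eta_\e+v^2)W(e(u))+S_\e(v),\qquad S_\e(v):=\e\gamma(\nabla v)^2+\frac{(1-v)^2}{4\e}.
\end{equation}
It was adapted in \cite{BFM} from the Ambrosio--Tortorelli functional \cite{AT} in order to compute the variational model of brittle fracture \cite{FM}; see \cite{Foc} for anisotropic surface terms. When $\gamma$ is the Euclidean norm and $\eta_\e\ll\e$, it $\Gamma$-converges to Griffith's energy \cite{Cha,CC}.

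One reason for the success of this model is that it selects crack paths without any prescribed rule for their direction. It is natural to ask which rule it follows. The $\Gamma$-limit does not answer this question, since it describes minimizers, whereas the usual algorithms only produce critical points \cite{Bou}. We therefore work with the following notion.

\begin{definition}
A pair $(u,v)\in H^1(B;\R^2)\times H^1(B;[0,1])$ is an \emph{equilibrium} of $\mathcal F_\e$ if, for all smooth compactly supported $\phi$ and $\psi$,
\begin{gather}
\int_B(\eta_\e+v^2)\,\sigma(u):D\phi=0,\label{equ}\\
\int_B\e\,\nabla(\gamma^2)(\nabla v)\cdot\nabla\psi+\Big(2vW(e(u))-\frac{1-v}{2\e}\Big)\psi=0.\label{eqv}
\end{gather}
When $\gamma$ is the Euclidean norm, an equilibrium is \emph{stable} if $\frac{\dd^2}{\dd t^2}\big|_{t=0}\mathcal F_\e(u+t\phi,v+t\psi)\ge0$ for all such $\phi,\psi$.
\end{definition}

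\subsection{The laws of the crack tip}
Near the tip of a traction-free crack, the displacement behaves like a field $u_K$ homogeneous of degree $1/2$. The two parameters $K=(K_I,K_{II})$ are the stress intensity factors of the opening and sliding modes. The configurational force on the tip, in the frame formed by the tangent and the normal, is
\begin{equation}\label{J}
J(K):=\frac1{E'}\big(K_I^2+K_{II}^2,\,-2K_IK_{II}\big),\qquad E':=\frac{4\mu(\lambda+\mu)}{\lambda+2\mu}.
\end{equation}
Griffith's criterion equates its first component with the toughness. The direction of the crack is classically fixed by a separate postulate, the \emph{principle of local symmetry} $K_{II}=0$ of Goldstein and Salganik \cite{GS}; see also \cite{CR}.

Hakim and Karma \cite{HK} derived both laws from a phase-field model by formal asymptotics, with arguments intended for a large class of such models. If $G_c(\theta)$ is the toughness in the direction $\theta$ and the crack has direction $0$, their laws at rest read
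\begin{equation}\label{HK}
J(K)=\big(G_c(0),\,G_c'(0)\big).
\end{equation}
For \eqref{energy} one has $G_c(\theta)=\gamma(-\sin\theta,\cos\theta)$. Their derivation assumes that, behind the tip, the solution is a single one-dimensional transition layer bounded by traction-free faces. For a general sequence of equilibria none of this is known. The limit crack might be covered several times, and it might be bridged by thin ligaments which carry force and energy.

To our knowledge there is no proof of \eqref{HK}, or of local symmetry, for limits of phase-field equilibria. A formal derivation of Griffith's criterion is given in \cite{SM}, and a version of that criterion at fixed $\e$ is proved in \cite{MN}. The convergence of critical points as $\e\to0$ has been studied for scalar displacements, where the two modes do not exist. After the one-dimensional analysis \cite{FLS}, Babadjian, Millot and Rodiac \cite{BMR} proved stationarity of the limit under convergence of the total energy. In the plane, Babadjian, Rakovsky and Rodiac \cite{BRR} reduced this assumption to convergence of the surface energy. For sharp cracks, local symmetry has been related to minimality in \cite{CFM}. Labourie, Lemenant and Nahon \cite{LLN} recently proved that tips of connected Griffith minimizers are in opening mode.

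\subsection{Main results}
Points of the plane are written $z=(x,y)=x+iy$, and $B_r$ is the disc of radius $r$ centered at $0$. We fix an arc with tip at the origin,
$$\Gamma:=\{(x,\omega(x)):x\le0\}\cap B,\qquad \omega\in C^{1,\alpha}(\R),\quad \omega=0\text{ on }[0,\infty),$$
where $\alpha\in(0,1)$. We consider equilibria $(u_\e,v_\e)$ along a sequence $\e\to0$, such that
\begin{itemize}
\item[(H1)] $\sup_\e\mathcal F_\e(u_\e,v_\e)<\infty$;
\item[(H2)] $u_\e\to u$ in $L^2(B;\R^2)$;
\item[(H3)] on each compact subset of $B\setminus\Gamma$, $v_\e\ge1/2$ for all small $\e$.
\end{itemize}
Then $u$ has traces on both sides of $\Gamma$. We denote their difference by $[u]$, and we say that the crack is \emph{open} if $[u]\ne0$ $\HH$-a.e.\ on $\Gamma$. We say that $u$ \emph{has stress intensity factors} $K$ if there is $u_0\in\R^2$ such that
$$u_r:=r^{-1/2}\big(u(r\,\cdot)-u_0\big)\to u_K\quad\text{and}\quad e(u_r)\to e(u_K)\qquad\text{in }L^2_{\rm loc}(\R^2)\text{ as }r\to0.$$
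Here and below, derivatives of functions that jump across a curve are taken pointwise off that curve.

Our first result makes no assumption on the limit of the energies.

\begin{theorem}\label{thm1}
Let $\gamma$ be the Euclidean norm, and assume {\rm(H1)--(H3)}. Then $u$ has stress intensity factors $K$, and the following properties hold.
\begin{itemize}
\item[\it(i)] $K_IK_{II}=0$.
\item[\it(ii)] If $m$ is any weak* limit point of the measures $\frac{(1-v_\e)^2}{2\e}\dd z$, then
$$\frac{K_I^2+K_{II}^2}{E'}=\lim_{r\to0}\frac{m(B_r)}r .$$
\item[\it(iii)] If the crack is open, this limit is bounded below by a positive absolute constant. In particular the tip is either in pure opening mode or in pure sliding mode.
\end{itemize}
\end{theorem}

The value of the limit in (ii) depends on the multiplicity of the crack. To fix it we use a condition at the tip only:
\begin{itemize}
\item[(H4)] the crack is open, and $S_\e(v_\e)\dd z\wsto s$ with $\displaystyle\limsup_{r\to0}\frac{s(B_r)}r\le G_c(0)$.
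\end{itemize}
The density bound holds if $s=\gamma(\nu)\HH\res\Gamma$, where $\nu$ is the normal to $\Gamma$. This is the local form of the assumption in \cite{BRR}. Nothing is required of the elastic energy beyond (H1).

\begin{theorem}\label{thm2}
For a general norm $\gamma$ as above, assume {\rm(H1)--(H4)}. Then $u$ has stress intensity factors $K$, and the laws \eqref{HK} hold:
$$\frac{K_I^2+K_{II}^2}{E'}=G_c(0),\qquad -\frac{2K_IK_{II}}{E'}=G_c'(0).$$
\end{theorem}

In the isotropic case these laws still allow a tip in pure sliding mode. It is excluded by the second variation.

\begin{theorem}\label{thm3}
Let $\gamma$ be the Euclidean norm, and assume {\rm(H1)--(H4)}. If the equilibria $(u_\e,v_\e)$ are stable, then
$$K_{II}=0\qquad\text{and}\qquad K_I^2=E'.$$
\end{theorem}

\begin{remark}
Given (H1) and (H3), Korn's inequality shows that (H2) holds along a subsequence whenever $u_\e$ is bounded in $L^p$ for some $p>2$. No relation between $\eta_\e$ and $\e$ is needed. The sign of $K_I$ is not determined, because \eqref{energy} is even in $u$.
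\end{remark}

\begin{remark}
The geometry of the limit crack is an assumption, as it is in the classical statement of the tip laws. We do not prove that limit cracks are arcs, we do not construct such equilibria, and we do not treat irreversible evolutions. We neither assume nor prove that the faces of $\Gamma$ are traction-free. The theorems show that any force transmitted across $\Gamma$ disappears in the blow-up at the tip.
\end{remark}

\subsection{Ideas of the proofs}
The conservation law associated with inner variations involves the Eshelby tensor. It contains the full gradient $Du_\e$, which the energy does not control. We transport the displacement as a $1$-form instead. This gives a law involving only $e(u_\e)$ and $u_\e$, which passes to the limit up to an unknown defect measure on $\Gamma$.

The only information available on the faces is that the traction does nonnegative work on the opening. We show that this sign is enough. It yields a perturbed form of Bonnet's monotonicity formula \cite{Bon} for the harmonic extension of $[u]$. Blow-ups are therefore classical tip fields, and the elastic defect has density zero at the tip. For traction-free cracks, related asymptotics are proved in \cite{CL,BCL,LLN}.

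For isotropic toughness the defect in the conservation law is a symmetric matrix measure, so holomorphic test fields only see its trace. Up to the elastic defect, this trace is the nonnegative measure $m$. Two explicit test fields then give both components of $J(K)$. The special role of the trace in two dimensions is also used in \cite{Bet,BRR}.

Under (H4) we obtain equipartition near the tip, and we pass to the limit in the first and second inner variations by the method of \cite{LM,Le,BMR}. Stability of a sliding tip would imply Hardy's inequality with constant $8/\pi^2>1/4$, which is false. Our perturbation bends the crack behind the tip, whereas \cite{LLN} excludes the sliding mode for minimizers by extending the crack at an angle.

\medskip
Section~\ref{sec2} recalls some facts from plane elasticity. Section~\ref{sec3} derives the limit identities, and Section~\ref{sec4} analyzes the displacement at the tip. Theorems~\ref{thm1} and~\ref{thm2} are proved in Section~\ref{sec5}, and Theorem~\ref{thm3} in Section~\ref{sec6}. The instability of the sliding mode is computed in the appendix.

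\section{Notation and preliminaries}\label{sec2}

We write $(DX)_{ki}=\partial_iX_k$, and we sum over repeated indices. Polar coordinates are $(r,\theta)$ with $|\theta|<\pi$. We set $L:=(-\infty,0]\times\{0\}$ and $\kappa:=\frac{\lambda+3\mu}{\lambda+\mu}$, so that $E'=\frac{8\mu}{\kappa+1}$. Jumps are upper traces minus lower traces. For a bounded weight $a$ and a vector field $X$ we define, with $e=e(u)$ and $\sigma=\sigma(u)$,
\begin{equation}\label{defB}
\BB_a(u;X):=\int a\Big[\big(W(e)\Id-2e\sigma\big):DX-\sigma_{ij}\,u_k\,\partial_{ij}X_k\Big],\qquad \BB:=\BB_1 .
\end{equation}

\subsection{Tip fields}
We use the following classical facts \cite{Rice}. The field $u_K$ is homogeneous of degree $1/2$, solves the Lam\'e system in $\R^2\setminus L$, and has zero traction on both faces of $L$. On $L$,
\begin{equation}\label{faces}
[u_K]=\frac8{E'}\sqrt{\frac{|x|}{2\pi}}\,(K_{II},K_I),\qquad \sigma_{11}^\pm=\mp\frac{2K_{II}}{\sqrt{2\pi|x|}}.
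\end{equation}
If $K_I=0$, the first component of $u_K$ is odd in $y$, the second is even, and
\begin{equation}\label{trace}
\tr\sigma(u_K)=-\frac{2K_{II}}{\sqrt{2\pi r}}\sin\frac\theta2 .
\end{equation}
The Eshelby tensor $\Sigma:=W(e(u_K))\Id-Du_K^T\sigma(u_K)$ is divergence free off $L$, and its flux through every circle $\partial B_r$ is the vector $J(K)$ in \eqref{J}; see \cite{BR,HK}.

\begin{lemma}\label{lemJ}
For $X\in C_c^\infty(\R^2;\R^2)$ we have $\BB(u_K;X)=-J(K)\cdot X(0)$.
\end{lemma}

\begin{proof}
Since the faces are traction-free, $\int\sigma_{ij}\partial_j(u_k\partial_iX_k)=0$ for $u=u_K$. Adding this to \eqref{defB} gives $\BB(u_K;X)=\int\Sigma:DX$. On the faces $\Sigma e_2=We_2$, and $W$ has the same value on both of them by \eqref{faces}. We integrate by parts outside $B_r$ and let $r\to0$.
\end{proof}

\subsection{The field generated by a jump}

\begin{lemma}\label{lemw}
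Let $j\in H^{1/2}(\R;\R^2)$ have compact support. Let $U$ be its Poisson extension in $\{y>0\}$, and set $U=0$ in $\{y<0\}$. There is a field $w$ with $Dw\in L^2$, $w-U\in H^1_{\rm loc}(\R^2)$ and $\dive\sigma(w)=0$ in $\R^2$, whose traction on the axis is $\frac{E'}4\partial_yU$. In particular
\begin{equation}\label{traction}
\int\sigma(w):D(\varphi U)=\frac{E'}4\int DU:D(\varphi U)
\end{equation}
for every compactly supported Lipschitz function $\varphi$.
\end{lemma}

\begin{proof}
This is the classical field of a distribution of dislocations. By density we may take $j$ smooth. The functions $Z_k=\partial_yU_k+i\partial_xU_k$ are holomorphic in $\{y>0\}$. Put $\Phi=\frac{E'}8(Z_2-iZ_1)$ for $y>0$, and $\Phi(z)=\frac{E'}8\big(\overline{Z_2(\bar z)}-i\overline{Z_1(\bar z)}\big)$ for $y<0$. The Kolosov--Muskhelishvili formulas \cite{Mus} provide a solution of the Lam\'e system in each half-plane with
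\begin{align*}
\sigma_{22}-i\sigma_{12}&=\Phi(z)+\Phi(\bar z)+(z-\bar z)\overline{\Phi'(z)},\\
2\mu\,\partial_x(w_1+iw_2)&=\kappa\Phi(z)-\Phi(\bar z)-(z-\bar z)\overline{\Phi'(z)} .
\end{align*}
On both sides of the axis the first expression equals $\frac{E'}4(\partial_yU_2-i\partial_yU_1)$. The jump of the second is $2\mu(j_1'+ij_2')$, so $[w]=j$ after adjusting a constant. Finally $\|Dw\|_{L^2}\le C\|\Phi\|_{L^2}\le C\|j\|_{H^{1/2}}$.
\end{proof}

\subsection{Morrey estimates}
We use the following form of Campanato's estimate. It follows from comparison with solutions of the homogeneous Lam\'e system and the usual iteration lemma \cite[Chapter 5]{GM}.

\begin{lemma}\label{lemC}
Let $q\in H^1(B_R;\R^2)$ solve $\dive(\sigma(q)+G)=0$, and let $0\le\beta<2$. If $\int_{B_r}|G|^2=O(r^\beta)$ as $r\to0$, then $\int_{B_r}|Dq|^2=O(r^\beta)$.
\end{lemma}

\section{Conservation laws and compactness results}\label{sec3}

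\subsection{Covariant inner variations}
For $X,w\in C_c^\infty(B;\R^2)$ and small $t$, set $\Phi_t={\rm id}+tX$ and $F_t=D\Phi_t$. We deform a pair $(u,v)$ by
\begin{equation}\label{var}
u^t\circ\Phi_t=F_t^{-T}(u+tw),\qquad v^t\circ\Phi_t=v.
\end{equation}
Differentiating $u+tw=F_t^T(u^t\circ\Phi_t)$ and taking symmetric parts gives $e(u^t)\circ\Phi_t=E_t(u+tw)$, where
$$E_t(u):=F_t^{-T}\big(e(u)-t\,(F_t^{-T}u)_k\,D^2X_k\big)F_t^{-1}.$$
Hence
\begin{equation}\label{Ft}
\mathcal F_\e(u^t,v^t)=\int_B\Big[(\eta_\e+v^2)W\big(E_t(u+tw)\big)+\e\gamma(F_t^{-T}\nabla v)^2+\frac{(1-v)^2}{4\e}\Big]\det F_t .
\end{equation}
Only $u$ and $e(u)$ appear on the right-hand side. From now on we write
$$a_\e:=\eta_\e+v_\e^2,\qquad T_\e:=S_\e(v_\e)\Id-\e\nabla v_\e\otimes\nabla(\gamma^2)(\nabla v_\e).$$

\begin{lemma}\label{lemN}
Every equilibrium $(u_\e,v_\e)$ satisfies
\begin{equation}\label{noether}
\BB_{a_\e}(u_\e;X)+\int_BT_\e:DX=0\qquad\text{for all }X\in C_c^\infty(B;\R^2).
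\end{equation}
If $\gamma$ is the Euclidean norm and the equilibrium is stable, then the second derivative of \eqref{Ft} at $t=0$ is nonnegative.
\end{lemma}

\begin{proof}
We first check interior regularity. The Caccioppoli inequality for \eqref{equ} and Gehring's lemma give $Du_\e\in L^p_{\rm loc}$ for some $p>2$. By homogeneity $\nabla(\gamma^2)(\xi)=D^2(\gamma^2)(\xi)\xi$. Thus \eqref{eqv} is a uniformly elliptic equation with right-hand side in $L^{p/2}_{\rm loc}$, and $v_\e$ is H\"older continuous, because the dimension is two. Schauder's estimates give $u_\e\in C^{1,\beta}$ for some $\beta>0$. The right-hand side of \eqref{eqv} is then locally bounded. Difference quotients and De Giorgi's theorem give $v_\e\in H^2_{\rm loc}\cap C^1$ with H\"older continuous gradient, and so $u_\e\in C^2$. In the Euclidean case the pair is smooth by iteration.

Consequently \eqref{var} is a $C^1$ curve in $H^1\times(H^1\cap L^\infty)$, and the derivative of \eqref{Ft} vanishes at $t=0$. For $w=0$ this is \eqref{noether}, since
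$$\partial_tE_t(u)|_{t=0}=-DX^Te(u)-e(u)DX-u_kD^2X_k .$$
In the Euclidean case the curve is smooth. At an equilibrium, the second derivative of the energy along it is the second variation in the direction of its velocity.
\end{proof}

\subsection{The limit identities}
Assume (H1)--(H3). We fix $r_0<1/4$ such that $|\omega'|\le1/4$ on $[-2r_0,0]$. By (H3), $u\in H^1_{\rm loc}(B\setminus\Gamma)$ and $e(u_\e)\wto e(u)$ in $L^2_{\rm loc}(B\setminus\Gamma)$. By (H1), $a_\e\to1$ boundedly in measure. Hence
$$\sqrt{a_\e}\,e(u_\e)\wto e(u),\qquad a_\e\sigma(u_\e)\wto\sigma(u)\qquad\text{in }L^2(B).$$
Korn's inequality on each side of the graph of $\omega$ shows that $u$ is $H^1$ up to $\Gamma$, and in particular $u\in H^1(B_{r_0}\setminus\Gamma)$. Put $\xi_\e:=\sqrt{a_\e}\,e(u_\e)-e(u)$. Along a subsequence, there are finite measures such that
$$\mathbb A\xi_\e:\xi_\e\wsto\rho,\qquad \xi_\e\,\mathbb A\xi_\e\wsto M,\qquad T_\e\wsto T,\qquad \frac{(1-v_\e)^2}{2\e}\wsto m .$$
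We have $\rho\ge0$, $\tr M=\rho$ and $|M|\le C\rho$. By Euler's identity, $\tr T=m$.

\begin{proposition}\label{proplim}
The measures $\rho,M,T,m$ are supported on $\Gamma$. Moreover $\dive\sigma(u)=0$ in $B$, and
\begin{gather}
\int_B\sigma(u):D(\varphi u)=-\int_B\varphi\dd\rho\qquad\text{for all }\varphi\in C_c^1(B),\label{work}\\
\BB(u;X)+\int_BDX:\dd\Theta=0\qquad\text{for all }X\in C_c^\infty(B;\R^2),\label{limnoether}
\end{gather}
where $\Theta:=\frac12\rho\,\Id-2M+T$. We have $\tr\Theta=m-\rho$, and $\Theta$ is symmetric if $\gamma$ is the Euclidean norm.
\end{proposition}

\begin{proof}
Equation \eqref{equ} passes to the limit. By (H2), $a_\e\sigma(u_\e)\otimes u_\e\wto\sigma(u)\otimes u$ in $L^1$. Testing \eqref{equ} with $\varphi u_\e$ therefore gives \eqref{work}, and \eqref{noether} gives \eqref{limnoether}. The matrix $\xi\,\mathbb A\xi=\lambda(\tr\xi)\xi+2\mu\xi^2$ is symmetric when $\xi$ is, and $T_\e$ is symmetric in the Euclidean case.

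Let $\varphi\in C_c^1(B\setminus\Gamma)$. Then $\varphi u\in H^1_0(B)$, so the left-hand side of \eqref{work} vanishes. Thus $\rho$ and $M$ are supported on $\Gamma$, and $a_\e W(e(u_\e))$ converges in $L^1_{\rm loc}(B\setminus\Gamma)$. Testing \eqref{eqv} with $(1-v_\e)\varphi^2$ yields
$$\int S_\e(v_\e)\varphi^2=\int v_\e(1-v_\e)W(e(u_\e))\varphi^2+\e\int(1-v_\e)\varphi\,\nabla(\gamma^2)(\nabla v_\e)\cdot\nabla\varphi .$$
The last term is $O(\e)$ by (H1). The first term on the right tends to zero, because $v_\e\le2a_\e$ on the support of $\varphi$ and $1-v_\e\to0$ boundedly in measure. So $T$ and $m$ are supported on $\Gamma$.
\end{proof}

\subsection{Lower bounds for open cracks}
The next lemma is the usual slicing argument behind the $\Gamma$-liminf inequality.

\begin{lemma}\label{lemslice}
Suppose that the crack is open. For $k\in\{1,2\}$, $\xi\in\R^2$ and every open set $O\subset B_{r_0}$,
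$$\liminf_{\e\to0}\int_O(1-v_\e)^k|\xi\cdot\nabla v_\e|\ge\frac2{k+1}\int_{\Gamma\cap O}|\xi\cdot\nu|\dd\HH .$$
\end{lemma}

\begin{proof}
Both sides are continuous and positively homogeneous in $\xi$. We may thus assume that $|\xi|=1$ and $[u]\cdot\xi\ne0$ a.e.\ on $\Gamma$, which excludes at most countably many directions. Take a subsequence realizing the lower limit, such that $(u_\e,v_\e)\to(u,1)$ in $L^2$ on almost every line $\ell$ parallel to $\xi$. For $\delta>0$, put
$$I_\e(\ell):=\int_{\ell\cap O}(1-v_\e)^k|\partial_\xi v_\e|+\delta\,v_\e^2|\partial_\xi(u_\e\cdot\xi)|^2 .$$
Consider a typical line, and a subsequence along which $I_\e(\ell)$ is bounded and tends to its lower limit. The function $u\cdot\xi$ jumps at each point of $\ell\cap\Gamma\cap O$. Hence the minimum of $v_\e$ on any neighborhood of such a point tends to $0$, since otherwise $u\cdot\xi$ would be $H^1$ there. On both sides $v_\e\to1$ in measure, so each such point contributes at least $2/(k+1)$ to $\liminf I_\e(\ell)$. Fatou's lemma, the area formula and (H1) give the claim with an error $C\delta$. Let $\delta\to0$.
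\end{proof}

\begin{lemma}\label{lemnondeg}
If $\gamma$ is the Euclidean norm and the crack is open, then $m(B_r)\ge cr$ for $r<r_0$, where $c>0$ is an absolute constant.
\end{lemma}

\begin{proof}
By \eqref{eqv}, $n_\e:=1-v_\e\in[0,1]$ satisfies $-\e^2\Delta n_\e+n_\e/4\ge0$. Let $D\subset B_{r_0}$ be a disc of radius $\e$. Since $\e^2\Delta v_\e\ge-1/4$, the Caccioppoli inequality gives $\int_D|\nabla v_\e|^2\le C$. The weak Harnack inequality \cite[Theorem 8.18]{GT}, valid for every finite exponent in the plane, gives
$$\Big(\e^{-2}\int_Dn_\e^4\Big)^{1/2}\le C\inf_Dn_\e^2\le C\e^{-2}\int_Dn_\e^2 .$$
By the Cauchy--Schwarz inequality, $\int_Dn_\e^2|\nabla v_\e|\le C\e^{-1}\int_Dn_\e^2$. We average over the centers of $D$ and apply Lemma~\ref{lemslice} with $k=2$, $\xi=e_2$ and $O=B_{r/2}$.
\end{proof}

\section{Blow-up of the displacement at the tip}\label{sec4}

In this section we only use that $\sigma(u)$ is divergence free and that \eqref{work} holds with $\rho\ge0$.

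\begin{proposition}\label{propblow}
Under {\rm(H1)--(H3)} we have $\rho(B_r)=o(r)$, and there is $u_0\in\R^2$ such that
\begin{equation}\label{growth}
\int_{B_r}|Du|^2\le Cr,\qquad\int_{B_r}|u-u_0|^2\le Cr^3\qquad\text{for }r\le r_0 .
\end{equation}
Every sequence $r\to0$ has a subsequence along which $u_r\to u_K$ and $e(u_r)\to e(u_K)$ in $L^2_{\rm loc}$, for some $K$. The set $\mathcal K$ of all such $K$ is connected, and $|K|$ is constant on $\mathcal K$.
\end{proposition}

\begin{proof}
Decreasing $\alpha$, we may assume that $\alpha<1/2$ and that $1/\alpha$ is not an integer.

\smallskip\noindent
{\it Step 1: the harmonic extension of the opening.} Let $\Psi(x,y)=(x,y+\omega(x))$. Put $\tilde u=u\circ\Psi$, $\tau=(\sigma(u)\circ\Psi)D\Psi^{-T}$, and let $\tilde\rho$ be the image of $\rho$ under $\Psi^{-1}$. Since $\det D\Psi=1$, in a small disc $B_{2r_1}$ we have
$$\dive\tau=0,\qquad\int\tau:D(\varphi\tilde u)=-\int\varphi\dd\tilde\rho .$$
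Moreover
\begin{equation}\label{G}
\tau=\sigma(\tilde u)+G,\qquad|G|\le C|z|^\alpha|D\tilde u| .
\end{equation}
Choose $\chi\in C_c^\infty(B_{2r_1})$ equal to $1$ on $B_{r_1}$. Let $U$ and $w$ be given by Lemma~\ref{lemw} for the jump $j=[\chi\tilde u]$ across the axis. The trace of $U$ vanishes for $x>0$. The fields $\tilde u-U$ and $q:=\tilde u-w$ belong to $H^1(B_{r_1})$, and
$$P:=\tau-\sigma(w)=\sigma(q)+G$$
is divergence free in $B_{r_1}$. For Lipschitz $\varphi$ with compact support in $B_{r_1}$ we have $\int\tau:D(\varphi U)=\int\tau:D(\varphi\tilde u)$. Hence, by \eqref{traction},
$$\frac{E'}4\int DU:D(\varphi U)+\int\varphi\dd\tilde\rho=-\int P:D(\varphi U).$$
Let $d(r):=\int_{B_r}|DU|^2$. Taking radial functions $\varphi$, we find for a.e.\ $r<r_1$
\begin{equation}\label{d}
d(r)+\frac4{E'}\tilde\rho(B_r)=\int_0^\pi U\cdot r\partial_rU\dd\theta+\mathcal E(r),
\end{equation}
where $|\mathcal E(r)|\le C\int_{B_r}|P||DU|+C\int_{\partial B_r}|P||U|$.

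\smallskip\noindent
{\it Step 2: monotonicity.} Since $U=0$ at $\theta=0$, Wirtinger's inequality gives $\int_0^\pi|U|^2\dd\theta\le4\int_0^\pi|\partial_\theta U|^2\dd\theta$. Therefore
$$rd'(r)-\int_0^\pi U\cdot r\partial_rU\dd\theta\ge H(r):=\int_0^\pi\Big|r\partial_rU-\frac U2\Big|^2\dd\theta .$$
Together with \eqref{d}, this yields
\begin{equation}\label{mono}
\Big(\frac{d(r)}r\Big)'\ge\frac1{r^2}\Big(H(r)+\frac4{E'}\tilde\rho(B_r)-|\mathcal E(r)|\Big).
\end{equation}
Wirtinger's inequality also gives $\int_{B_r}|U|^2\le4r^2d(r)$, and so
\begin{equation}\label{err}
\int_r^{2r}|\mathcal E(t)|\dd t\le Cr\,\|P\|_{L^2(B_{2r})}\,d(2r)^{1/2}.
\end{equation}

\smallskip\noindent
{\it Step 3: optimal growth.} Suppose that, for some $\beta\in[0,1]$,
\begin{equation}\label{beta}
\int_{B_r}|D\tilde u|^2+|DU|^2=O(r^\beta).
\end{equation}
By \eqref{G} and Lemma~\ref{lemC} applied to $q$, we get $\int_{B_r}|P|^2=O(r^{\beta+2\alpha})$. Thus \eqref{err} is $O(r^{1+\beta+\alpha})$. If $\beta+\alpha\ne1$, integrating \eqref{mono} from $r$ to $r_1/2$ gives $d(r)=O(r^{\beta'})$, with $\beta'=\min\{1,\beta+\alpha\}$. Now
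$$\dive\big(\sigma(\tilde u-U)+\sigma(U)+G\big)=0\qquad\text{in }B_{r_1},$$
so Lemma~\ref{lemC} gives \eqref{beta} with exponent $\beta'$. Starting from $\beta=0$, we reach $\beta=1$ in finitely many steps. This is the first bound in \eqref{growth}. The second follows from Poincar\'e's inequality on the slit discs $B_r\setminus L$, by summing the differences of the mean values of $\tilde u$ over dyadic radii.

With $\beta=1$, estimate \eqref{err} shows that $|\mathcal E(r)|/r^2$ is integrable at $0$. As $d(r)/r$ is bounded, \eqref{mono} implies that $d(r)/r$ has a limit $d_0$, and that
\begin{equation}\label{dini}
\int_0^{r_1/2}\frac{H(r)+\tilde\rho(B_r)}{r^2}\dd r<\infty .
\end{equation}
Since $\tilde\rho(B_r)$ is nondecreasing in $r$, it is $o(r)$, and the same holds for $\rho(B_r)$.

\smallskip\noindent
{\it Step 4: identification of blow-ups.} Along a subsequence, $U_r:=r^{-1/2}U(r\,\cdot)$ converges weakly in $H^1$ on every upper half-disc to a harmonic map $\bar U$ vanishing on the positive axis. By \eqref{dini}, $\bar U$ is homogeneous of degree $1/2$. Hence $\bar U=k|z|^{1/2}\sin(\theta/2)$ for some $k\in\R^2$. Integrate \eqref{d} over $(r,2r)$, divide by $r^2$ and pass to the limit. This gives $d_0=\pi|k|^2/4$, so $|k|$ does not depend on the subsequence.

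We may also assume that $\tilde u_r:=r^{-1/2}(\tilde u(r\,\cdot)-u_0)$ converges weakly in $H^1(B_R\setminus L)$, for all $R$, to some $\bar u$. By \eqref{G}, $\dive\sigma(\bar u)=0$ in $\R^2$. The jump of $\bar u$ on $L$ is $k|x|^{1/2}$. Choose $K$ so that $u_K$ has the same jump, according to \eqref{faces}. Then $\bar u-u_K$ is an entire solution of the Lam\'e system with $\int_{B_R}|\bar u-u_K|^2\le CR^3$ for all $R>0$. It is constant by interior estimates as $R\to\infty$, and the constant is zero as we see by letting $R\to0$.

The rescalings of $\Psi$ tend to the identity in $C^1_{\rm loc}$. Hence $u_r\to u_K$ and $Du_r\wto Du_K$ in $L^2_{\rm loc}$. For $\varphi\ge0$, identity \eqref{work} gives
\begin{align*}
\limsup\int\varphi\,\sigma(u_r):e(u_r)&\le-\lim\int\sigma(u_r)u_r\cdot\nabla\varphi\\
&=-\int\sigma(u_K)u_K\cdot\nabla\varphi=\int\varphi\,\sigma(u_K):e(u_K),
\end{align*}
because $u_K$ is traction-free. So the strains converge strongly. Finally, $r\mapsto u_r$ is a continuous curve in $L^2(B)$ which is relatively compact as $r\to0$. Its set of limit points is therefore connected.
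\end{proof}

Adding a constant to $u_\e$ preserves the equations, so from now on we assume $u_0=0$.

\section{Balance of forces at the tip}\label{sec5}

\subsection{Isotropic toughness}

\begin{proof}[Proof of Theorem~\ref{thm1}]
{\it Step 1: holomorphic test fields.} Let $Y$ be a smooth complex-valued function equal to $1/(1-z)$ for $|z-1|\ge1/2$. Let $\zeta\in C_c^\infty(B_{r_0})$ equal $1$ on $B_{r_0/2}$. For $b\in\{1,i\}$ and small $r$, consider the vector field
$$X_r(z):=b\,\zeta(z)\,rY(z/r).$$
Outside $B_{r_0/2}$ we have $DX_r=O(r^2)$. Near $\Gamma\cap B_{r_0/2}$, the field $X_r=br^2/(r-z)$ is holomorphic, so the symmetric part of $DX_r$ is $\re\big(br^2/(r-z)^2\big)\Id$. As $\Theta$ is symmetric and supported on $\Gamma$, identity \eqref{limnoether} becomes
$$\frac1r\int_{B_{r_0/2}}\re\frac{br^2}{(r-z)^2}\dd(m-\rho)=-\BB(u_r;Y_r)+O(r),\qquad Y_r:=b\,\zeta(r\,\cdot)\,Y .$$
Uniformly in $r$ we have $|D^kY_r|\le C(1+|z|)^{-1-k}$ for $k\le2$. By \eqref{growth}, the region $\{|z|\ge R\}$ contributes $O(1/R)$ to $\BB(u_r;Y_r)$ for $R\ge1$. So $\BB(u_r;Y_r)$ is bounded. Along a sequence with blow-up $u_K$ it converges to $\BB(u_K;bY)$, which equals $-J(K)\cdot b$ by Lemma~\ref{lemJ} and the same tail estimate.

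On $\Gamma$ we have $|r-z|^2\ge r^2+|z|^2$. Since $\rho(B_t)=o(t)$, the contribution of $\rho$ tends to zero. We conclude that
\begin{equation}\label{key}
N_b(r):=\frac1r\int_{B_{r_0/2}}\re\frac{br^2}{(r-z)^2}\dd m
\end{equation}
is bounded, and that it converges to $J(K)\cdot b$ along every sequence with blow-up $u_K$.

\smallskip\noindent
{\it Step 2: the normal component.} On $\Gamma\cap B_{r_0}$ we have $|y|\le|x|/4$, and hence $\re(r-z)^{-2}\ge\frac12|r-z|^{-2}$. As $m\ge0$, the bound on $N_1$ gives
\begin{equation}\label{mgrowth}
m(B_r)\le Cr .
\end{equation}
Next, $|\im(r-z)^{-2}|\le2|y|\,|r-z|^{-3}$, and $|y|\le C|z|^{1+\alpha}$ on $\Gamma$. Summing over dyadic annuli and using \eqref{mgrowth}, we find
$$|N_i(r)|\le Cr\int\frac{|z|^{1+\alpha}}{(r+|z|)^3}\dd m\le Cr^\alpha .$$
Thus $K_IK_{II}=0$ for every $K\in\mathcal K$. Since $|K|$ is constant on $\mathcal K$, this set is finite. It is connected, so it is a single point. Hence $u$ has stress intensity factors, and (i) holds.

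\smallskip\noindent
{\it Step 3: the tangential component.} We now know that $N_1(r)\to J_1:=|K|^2/E'$ as $r\to0$. Let $\bar m$ be a weak* limit point of the measures $r^{-1}m(r\,\cdot)$. It is supported on $L$. Passing to the limit in $N_1(tr)$ with the help of \eqref{mgrowth}, we obtain
$$\int_L\frac{\dd\bar m}{(t+|x|)^2}=\frac{J_1}t\qquad\text{for all }t>0 .$$
The left-hand side is the Laplace transform of $p\mapsto p\int e^{-p|x|}\dd\bar m$, so it determines $\bar m$. The measure $J_1\HH\res L$ satisfies the same identity. Therefore $\bar m=J_1\HH\res L$, which proves (ii). Item (iii) follows from Lemma~\ref{lemnondeg}.
\end{proof}

\subsection{Multiplicity one and anisotropic toughness}
We write $G_0:=G_c(0)=\gamma(e_2)$. If $(u_\e,v_\e)$ is an equilibrium, then $\big(r^{-1/2}u_\e(r\,\cdot),v_\e(r\,\cdot)\big)$ is an equilibrium in $B_{1/r}$, with internal length $\e/r$ and the same residual stiffness. This rescaling preserves stability.

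\begin{lemma}\label{lemdiag}
Assume {\rm(H1)--(H4)}, and let $K\in\mathcal K$. There are rescaled equilibria $(u_j,v_j)$, with internal lengths $\delta_j\to0$ and weights $a_j$, such that locally in $\R^2$:
\begin{gather}
u_j\to u_K,\qquad a_j\to1,\qquad\sqrt{a_j}\,e(u_j)\to e(u_K)\qquad\text{in }L^2,\label{diag1}\\
\delta_j(\partial_xv_j)^2\to0\quad\text{in }L^1,\label{diag2}\\
\delta_j(\partial_yv_j)^2\wsto\frac1{2G_0}\HH\res L,\qquad\frac{(1-v_j)^2}{4\delta_j}\wsto\frac{G_0}2\HH\res L .\label{diag3}
\end{gather}
\end{lemma}

\begin{proof}
Let $\xi=\nabla\gamma(e_2)$. Then $\xi\cdot e_2=G_0$ and $|\xi\cdot p|\le\gamma(p)$, with equality only when $p$ is parallel to $e_2$. Consider the excess
\begin{align*}
Q_\e(v)&:=S_\e(v)-(1-v)|\xi\cdot\nabla v|\\
&\phantom{:}=\e\big(\gamma(\nabla v)^2-(\xi\cdot\nabla v)^2\big)+\Big(\sqrt\e\,|\xi\cdot\nabla v|-\frac{1-v}{2\sqrt\e}\Big)^2\ge0 .
\end{align*}
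Lemma~\ref{lemslice} with $k=1$ shows that $s\ge|\xi\cdot\nu|\HH\res\Gamma$ in $B_{r_0}$. With (H4), this implies $r^{-1}s(r\,\cdot)\wsto G_0\HH\res L$, and also
$$\limsup_{\e\to0}\int_{B_r}Q_\e(v_\e)\le s(\overline B_r)-\int_{\Gamma\cap B_r}|\xi\cdot\nu|\dd\HH=o(r).$$
By Proposition~\ref{propblow}, $\limsup_\e\int_{B_r}|\xi_\e|^2\le C\rho(\overline B_r)=o(r)$.

Take $r_j\to0$ with blow-up $u_K$, and choose $\e_j$ small enough depending on $r_j$. By a diagonal argument, the rescaled equilibria satisfy \eqref{diag1} and
$$S_{\delta_j}(v_j)\wsto G_0\HH\res L,\qquad Q_{\delta_j}(v_j)\to0\quad\text{in }L^1_{\rm loc}.$$
For each $t>0$ there is $C_t$ such that $p_1^2\le t|p|^2+C_t\big(\gamma(p)^2-(\xi\cdot p)^2\big)$ for all $p$. This gives \eqref{diag2}. The convergence of $Q_{\delta_j}(v_j)$ also shows that the two terms of $S_{\delta_j}(v_j)$ differ by a quantity tending to zero in $L^1_{\rm loc}$. Together with \eqref{diag2}, this gives \eqref{diag3}.
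\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $K\in\mathcal K$. The map $\nabla(\gamma^2)$ is Lipschitz, odd and homogeneous of degree one. By \eqref{diag2} and \eqref{diag3}, the tensors $T_j$ associated with $v_j$ converge weakly* to
$$\big(G_0\Id-e_2\otimes\nabla\gamma(e_2)\big)\HH\res L .$$
We have $\nabla\gamma(e_2)=(-G_c'(0),G_0)$. Using \eqref{diag1}, we pass to the limit in \eqref{noether} and obtain
$$0=\BB(u_K;X)+\int_L\big(G_0\,\partial_xX_1+G_c'(0)\,\partial_xX_2\big)\dd x$$
for all $X\in C_c^\infty(\R^2;\R^2)$. By Lemma~\ref{lemJ}, this is \eqref{HK}. These two equations determine $(K_I+K_{II})^2$ and $(K_I-K_{II})^2$. Thus the connected set $\mathcal K$ is finite, and hence a single point.
\end{proof}

\section{The limit of the second inner variation}\label{sec6}

For $X,w\in C_c^\infty(\R^2;\R^2)$ supported in a disc $B_R$, we define
\begin{equation}\label{I}
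I(t):=\int_{B_R}W\big(E_t(u_K+tw)\big)\det F_t+\frac12\int_{L\cap B_R}\big(|F_t^{-T}e_2|^2+1\big)\det F_t\dd x .
\end{equation}
The following lemma is proved in the appendix.

\begin{lemma}\label{leminst}
If $K_I=0$ and $K_{II}^2=E'$, there exist $X$ and $w$ such that $I''(0)<0$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm3}]
By Theorem~\ref{thm2}, $K_IK_{II}=0$ and $|K|^2=E'$. Let $(u_j,v_j)$ be given by Lemma~\ref{lemdiag}, and fix $X$ and $w$. By Lemma~\ref{lemN}, the second derivative at $t=0$ of \eqref{Ft} for $(u_j,v_j)$ is nonnegative.

Its elastic part is the integral of a quadratic form in $\big(\sqrt{a_j}\,e(u_j),\sqrt{a_j}\,u_j,\sqrt{a_j}\big)$, with fixed smooth compactly supported coefficients. It converges by \eqref{diag1}. Its surface part is linear in $\delta_j\nabla v_j\otimes\nabla v_j$ and $(1-v_j)^2/(4\delta_j)$, again with such coefficients. It converges by \eqref{diag2} and \eqref{diag3}, where now $G_0=1$. The limit of the sum is $I''(0)$. So $I''(0)\ge0$ for all $X$ and $w$, and Lemma~\ref{leminst} excludes $K_I=0$. Hence $K_{II}=0$ and $K_I^2=E'$.
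\end{proof}

\appendix
\section{Instability of the sliding mode}

\begin{proof}[Proof of Lemma~\ref{leminst}]
We write $u=u_K$ and $\sigma=\sigma(u_K)$.

\smallskip\noindent
{\it Step 1: the second variation.} Let $f,h\in C_c^\infty(-\infty,0)$. Let $X=(yh(x),f(x))$, multiplied by a cut-off in $y$ equal to $1$ near $0$. Then $\Phi_t$ maps $L$ onto the graph of $tf$. On $L$ we have $\det F_t=1-t^2hf'$ and $|F_t^{-T}e_2|^2(\det F_t)^2=1+t^2f'^2$. So the coefficient of $t^2$ in the second integral of \eqref{I} is $\frac12\int f'^2$.

The first integral of \eqref{I} is the elastic energy of the field $u^t$ from \eqref{var}, in the disc slit along this graph. Near the support of $X$, extend $u$ smoothly across $L$ from each side. On each side we have $u^t=u+t\phi+t^2\hat\phi+O(t^3)$, where
\begin{equation}\label{phi}
\phi=w-Du\,X-DX^Tu .
\end{equation}
Since $u$ is traction-free, $\int\sigma:e(\hat\phi)=0$. Expanding the integrals over the two moving domains, we see that the coefficient of $t^2$ in the elastic energy is
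$$\int W(e(\phi))-\int_Lf\,[\sigma:e(\phi)]\dd x-\frac12\int_Lf^2\,[\partial_yW(e(u))]\dd x .$$

On both faces $\sigma_{12}=\sigma_{22}=0$, so $e_{12}(u)=0$ and $\partial_y\sigma_{22}=-\partial_x\sigma_{12}=0$ there. By \eqref{trace}, $\partial_y\tr\sigma=0$ on the faces, and so $\partial_y\sigma_{11}=0$ too. Hence $\partial_yW(e(u))=e(u):\partial_y\sigma=0$ on the faces.

By parity, $[u_2]=[\partial_yu_1]=0$. Thus \eqref{phi} gives
\begin{equation}\label{jump}
[\phi_1]=0,\qquad[\phi_2]=-f\,[\partial_yu_2]-h\,[u_1].
\end{equation}
Put $g:=f\sigma_{11}^+$. As $\sigma_{11}^-=-\sigma_{11}^+$, we obtain
\begin{equation}\label{second}
\frac12I''(0)=\frac12\int f'^2\dd x+\int W(e(\phi))+2\int g'\phi_1(x,0)\dd x .
\end{equation}

\smallskip\noindent
{\it Step 2: choice of $\phi$.} Let $p$ be the Poisson extension of $g$ to $\{y>0\}$, and let $p^*$ be its harmonic conjugate vanishing at infinity. For $y>0$ set
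$$2\mu\phi_1=\frac{\kappa+1}2\,p^*+y\,\partial_xp,\qquad2\mu\phi_2=-\frac{\kappa-1}2\,p+y\,\partial_yp .$$
Extend $\phi_1$ evenly and $\phi_2$ oddly in $y$. Then $[\phi_1]=0$, and $[\phi_2]=-\frac{\kappa-1}{2\mu}g$ belongs to $C_c^\infty(-\infty,0)$. Since $[u_1]\neq0$ on the negative axis, we can choose $h$ so that \eqref{jump} holds. The field $w$ defined by \eqref{phi} then has no jump. It belongs to $H^1_{\rm loc}(\R^2)$, with $w=O(|z|^{-1})$ and $Dw=O(|z|^{-2})$ at infinity. By truncation and mollification, the value of \eqref{second} for this $\phi$ is a limit of values given by fields $w\in C_c^\infty$.

A direct computation gives, for $y>0$,
$$\sigma_{11}(\phi)=-2\partial_yp+y\,\partial_{xx}p,\qquad\sigma_{12}(\phi)=\partial_xp+y\,\partial_{xy}p,\qquad\sigma_{22}(\phi)=-y\,\partial_{xx}p .$$
This stress is divergence free, and its traction on the axis is $(g',0)$. On the axis we also have $\partial_x\phi_1=-\frac2{E'}\partial_yp$. Let
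$$N(g):=-\int g\,\partial_yp(x,0)\dd x=\frac1{2\pi}\iint\frac{|g(x)-g(x')|^2}{|x-x'|^2}\dd x\dd x' .$$
Integrating by parts in the upper half-plane and using the symmetry, we find
$$\int_{\R^2}W(e(\phi))=-\int g'\phi_1(x,0)\dd x=\frac2{E'}N(g).$$
So \eqref{second} equals $\frac12\int f'^2-\frac2{E'}N(g)$.

\smallskip\noindent
{\it Step 3: Hardy's inequality.} The function $g$ vanishes for $x>0$. Keeping only the pairs $(x,x')$ of opposite signs gives $N(g)\ge\frac1\pi\int g^2/|x|$. By \eqref{faces}, $g^2=2E'f^2/(\pi|x|)$. Therefore \eqref{second} is at most
$$\frac12\Big(\int f'^2\dd x-\frac8{\pi^2}\int\frac{f^2}{x^2}\dd x\Big).$$
The infimum of $\int f'^2\big/\int f^2x^{-2}$ over $C_c^\infty(-\infty,0)$ is $1/4$, which is less than $8/\pi^2$. So this quantity is negative for a suitable $f$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} L. Ambrosio, V. M. Tortorelli, Approximation of functionals depending on jumps by elliptic functionals via $\Gamma$-convergence, \emph{Comm. Pure Appl. Math.} 43 (1990), 999--1036.

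\bibitem{BCL} J.-F. Babadjian, A. Chambolle, A. Lemenant, Energy release rate for non-smooth cracks in planar elasticity, \emph{J. \'Ec. polytech. Math.} 2 (2015), 117--152.

\bibitem{BMR} J.-F. Babadjian, V. Millot, R. Rodiac, On the convergence of critical points of the Ambrosio--Tortorelli functional, \emph{Ann. Inst. H. Poincar\'e C} 41 (2024).

\bibitem{BRR} J.-F. Babadjian, M. Rakovsky, R. Rodiac, Critical points of the two-dimensional Ambrosio--Tortorelli functional with convergence of the phase-field energy, arXiv:2601.10875.

\bibitem{Bet} F. Bethuel, Asymptotics for two-dimensional vectorial Allen--Cahn systems, \emph{Acta Math.} 234 (2025).

\bibitem{Bon} A. Bonnet, On the regularity of edges in image segmentation, \emph{Ann. Inst. H. Poincar\'e C} 13 (1996), 485--528.

\bibitem{Bou} B. Bourdin, Numerical implementation of the variational formulation for quasi-static brittle fracture, \emph{Interfaces Free Bound.} 9 (2007), 411--430.

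\bibitem{BFM} B. Bourdin, G. A. Francfort, J.-J. Marigo, Numerical experiments in revisited brittle fracture, \emph{J. Mech. Phys. Solids} 48 (2000), 797--826.

\bibitem{BR} B. Budiansky, J. R. Rice, Conservation laws and energy-release rates, \emph{J. Appl. Mech.} 40 (1973), 201--203.

\bibitem{Cha} A. Chambolle, An approximation result for special functions with bounded deformation, \emph{J. Math. Pures Appl.} 83 (2004), 929--954.

\bibitem{CC} A. Chambolle, V. Crismale, A density result in $GSBD^p$ with applications to the approximation of brittle fracture energies, \emph{Arch. Ration. Mech. Anal.} 232 (2019), 1329--1378.

\bibitem{CFM} A. Chambolle, G. A. Francfort, J.-J. Marigo, When and how do cracks propagate?, \emph{J. Mech. Phys. Solids} 57 (2009), 1614--1622.

\bibitem{CL} A. Chambolle, A. Lemenant, The stress intensity factor for non-smooth fractures in antiplane elasticity, \emph{Calc. Var. Partial Differential Equations} 47 (2013), 589--610.

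\bibitem{CR} B. Cotterell, J. R. Rice, Slightly curved or kinked cracks, \emph{Int. J. Fracture} 16 (1980), 155--169.

\bibitem{Foc} M. Focardi, On the variational approximation of free-discontinuity problems in the vectorial case, \emph{Math. Models Methods Appl. Sci.} 11 (2001), 663--684.

\bibitem{FLS} G. A. Francfort, N. Q. Le, S. Serfaty, Critical points of Ambrosio--Tortorelli converge to critical points of Mumford--Shah in the one-dimensional Dirichlet case, \emph{ESAIM Control Optim. Calc. Var.} 15 (2009), 576--598.

\bibitem{FM} G. A. Francfort, J.-J. Marigo, Revisiting brittle fracture as an energy minimization problem, \emph{J. Mech. Phys. Solids} 46 (1998), 1319--1342.

\bibitem{GM} M. Giaquinta, L. Martinazzi, \emph{An introduction to the regularity theory for elliptic systems, harmonic maps and minimal graphs}, 2nd ed., Edizioni della Normale, 2012.

\bibitem{GT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

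\bibitem{GS} R. V. Goldstein, R. L. Salganik, Brittle fracture of solids with arbitrary cracks, \emph{Int. J. Fracture} 10 (1974), 507--523.

\bibitem{HK} V. Hakim, A. Karma, Laws of crack motion and phase-field models of fracture, \emph{J. Mech. Phys. Solids} 57 (2009), 342--368.

\bibitem{LLN} C. Labourie, A. Lemenant, M. Nahon, Regularity of planar Griffith minimizers with connected cracks through a monotonicity formula, arXiv:2611.09562.

\bibitem{Le} N. Q. Le, On the second inner variation of the Allen--Cahn functional and its applications, \emph{Indiana Univ. Math. J.} 60 (2011), 1843--1856.

\bibitem{LM} S. Luckhaus, L. Modica, The Gibbs--Thompson relation within the gradient theory of phase transitions, \emph{Arch. Ration. Mech. Anal.} 107 (1989), 71--83.

\bibitem{MN} E. Maggiorelli, M. Negri, Energy release and Griffith's criterion for phase-field fracture, \emph{ESAIM Control Optim. Calc. Var.} 32 (2026), Paper 12.

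\bibitem{Mus} N. I. Muskhelishvili, \emph{Some basic problems of the mathematical theory of elasticity}, Noordhoff, 1953.

\bibitem{Rice} J. R. Rice, Mathematical analysis in the mechanics of fracture, in \emph{Fracture: an advanced treatise}, Vol. 2, Academic Press, 1968, 191--311.

\bibitem{SM} P. Sicsic, J.-J. Marigo, From gradient damage laws to Griffith's theory of crack propagation, \emph{J. Elasticity} 113 (2013), 55--74.

\end{thebibliography}

\end{document}
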